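\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,xcolor,fullpage}
\usepackage[hidelinks]{hyperref}

\definecolor{light-gray}{gray}{0.88}
\newcommand{\stored}[1]{\par\smallskip\noindent\colorbox{light-gray}{\parbox{\dimexpr\linewidth-2\fboxsep}{#1}}\par\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\newcommand{\first}{\mathsf{first}}
\newcommand{\last}{\mathsf{last}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\T}{\mathbb{T}}

\title{Constant-Approximate Flow Labeling in Directed Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the vertices of a directed planar graph with polynomially bounded capacities can be given labels of $\tilde O(1)$ bits, so that the labels of $s$ and $t$ alone determine, in $\tilde O(1)$ time, the value of a maximum $s$-to-$t$ flow up to a constant factor. The fastest earlier solution of total size $\tilde O(n)$ was a centralized $(1+\varepsilon)$-approximate oracle with $\tilde O(n^{3/4})$ query time [SODA'24].
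\end{abstract}

\section{Introduction}

Once we know that $t$ is reachable from $s$, the next basic question is how much can be sent from $s$ to $t$. We write $\lambda(s,t)$ for the value of a maximum $s$-to-$t$ flow, which is also the capacity of a minimum $s$-to-$t$ cut. In a directed planar graph, one such value can be computed in $O(n\log n)$ time~\cite{BK}, and all of them in $\tilde O(n^2)$ time~\cite{LNSW}.

\paragraph{Flow oracles.}
A \emph{flow oracle} is a data structure that reports $\lambda(s,t)$ for a query pair $s,t$. In undirected graphs the Gomory--Hu tree~\cite{GH} represents all these values in linear space. If the graph is also planar, an oracle with constant query time can be built in near-linear time~\cite{BSW}. See~\cite{FGMPP} for recent work on the dynamic problem. Directed graphs have no such cut trees~\cite{Benczur}. In a general directed graph, even telling zero flow from positive flow requires $\Omega(n^2)$ bits.

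\paragraph{Flow oracles in directed planar graphs.}
Planarity removes this last obstacle. Thorup's reachability oracle~\cite{Thorup} decides whether $\lambda(s,t)>0$ with $\tilde O(n)$ space and $\tilde O(1)$ query time. Italiano, Karczmarz and Parotsidis~\cite{IKP} decide, within the same bounds, whether there are two disjoint $s$-to-$t$ paths. Larger values have turned out to be much harder. The first nontrivial oracles for them are due to Karczmarz~\cite{Karczmarz}. For polynomially bounded capacities, he gave an exact oracle with subquadratic space and sublinear query time. He also gave a $(1+\varepsilon)$-approximate oracle with near-linear preprocessing time and $\tilde O(n^{3/4})$ query time.

\paragraph{Flow labeling.}
In a \emph{labeling scheme} the oracle is split among the vertices, and a query may read only the labels of the vertices it names. Undirected graphs have exact flow labels of polylogarithmic size~\cite{KKKP}. For directed planar graphs, labels of this size are known for reachability and approximate distances~\cite{Thorup}. Chechik, Mozes and Weimann~\cite{CMW} obtained them for reachability under a vertex failure, and Boneh et al.~\cite{BCGMW} extended this to approximate distances.

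None of these results estimates flows well. Applying Thorup's labels to the edges above each capacity threshold gives the width of the widest path, which approximates $\lambda(s,t)$ only to within a factor of $O(n)$. We are not aware of any published structure of near-linear size, labeling or oracle, that has polylogarithmic query time and a subpolynomial approximation ratio. Is a constant ratio possible?

\paragraph{Our results.}
We show that it is, even with labels.

\begin{theorem}\label{thm:main}
Let $G$ be a directed planar graph with $n$ vertices and integer edge capacities in $[0,W]$. Its vertices can be given labels of $O(\log^4 n\log(nW))$ bits such that, from the labels of any two distinct vertices $s,t$, one can compute in $O(\log^3 n\log(nW))$ time a number $\tilde\lambda$ with
\[
\tilde\lambda\le\lambda(s,t)\le 21\,\tilde\lambda .
\]
If the vertices have integer capacities as well, the same holds with $42$ in place of $21$. The labels are computed in expected polynomial time and are correct on all queries.
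\end{theorem}

Storing all labels gives an oracle of size $\tilde O(n)$ with $\tilde O(1)$ query time. With unit capacities, the labels approximate the number of edge-disjoint, or of internally vertex-disjoint, $s$-to-$t$ paths. Some approximation is necessary, since exact labels need $\Omega(\sqrt n)$ bits (Section~\ref{sec:exact}). We do not obtain a ratio of $1+\varepsilon$ or near-linear construction time. In these two respects the oracle of~\cite{Karczmarz} remains better.

Our approach, like that of~\cite{CMW}, builds on~\cite{Thorup}. To certify that $s$ reaches $t$, find a separator path $P$ on which the first vertex reachable from $s$ is no later than the last vertex that reaches $t$. The difficulty addressed in~\cite{CMW} is that a failure may break $P$ itself. Two of the tools used there are the following. Planarity confines the places that a vertex reaches on $P$ to a few intervals. A nested family, in their case of detours, costs only a logarithmic factor if one tracks where the size halves.

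Flows raise a stronger form of the same difficulty. A cut can break $P$ in many places, and the query does not say where. Moreover, a large flow may consist of many thin paths, none of which is wide enough to certify anything. We therefore replace the separator path by a whole \emph{flow}, from which we sample paths. A small cut rarely breaks a sampled path.

The main task is to choose a few such flows per vertex, so that a constant fraction of every $s$-to-$t$ flow meets a constant fraction of a flow chosen by both $s$ and $t$. Two steps here resemble the two tools of~\cite{CMW}. The paths of a planar flow are arranged around a circle, and those that meet a given connected set form an interval. We represent each flow by one path from the middle of its narrowest part. If two representatives meet, then either their flows meet substantially, or one flow is nested in the narrow part of the other and is at most half as wide. Grouping flows by the logarithm of their width rules out the second possibility. The proof is self-contained.

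\section{Preliminaries}\label{sec:prelim}

We assume that $n\ge3$ and that $G$ has no loops and no two edges with the same tail and head. The capacity of an edge $e$ is $c(e)$. The word \emph{connected} always ignores edge directions. By adding edges of capacity zero we make $G$ connected, and we fix a planar embedding. Two subgraphs \emph{meet} if they share a vertex. Logarithms are in base $2$. As in~\cite{CMW}, the information stored in the labels is shown on a gray background.

\paragraph{The decomposition.}
A planar graph with a rooted spanning tree has a balanced separator made of three root paths~\cite{LT,Thorup}. We need a version in which the root paths may cross each other and do not form a tree. It may be known, and we include a proof.

\begin{claim}\label{claim:three}
Let $U$ be a connected undirected planar graph, $r$ a vertex, and $K$ a set of vertices. For every vertex $v$ let $P_v$ be a path between $v$ and $r$. There are vertices $u,v,w$ such that every component of $U\setminus(P_u\cup P_v\cup P_w)$ contains at most $|K|/2$ vertices of $K$.
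\end{claim}

\begin{proof}
This is trivial if $U$ has fewer than three vertices. Otherwise we may take $U$ to be simple and triangulate it, since adding edges only merges components. Fix a face $o$. Every edge set $C$ with all degrees even is the boundary, modulo $2$, of a unique set of faces $\mathrm{int}(C)$ that excludes $o$. The map $C\mapsto\mathrm{int}(C)$ is linear over $\mathbb F_2$.

Call a component \emph{heavy} if it contains more than $|K|/2$ vertices of $K$. Suppose that for every face $F=uvw$ the graph $U\setminus(P_u\cup P_v\cup P_w)$ has a heavy component $H_F$. Then for every edge $e=uv$ the graph $U\setminus(P_u\cup P_v)$ has a unique heavy component $H_e$, and $H_F\subseteq H_e$ for both faces $F$ at $e$.

Let $C_e=P_u+e+P_v$, a sum of edge sets modulo $2$. No edge of $C_e$ touches the connected set $H_e$. Hence the faces incident to $H_e$ are either all in $\mathrm{int}(C_e)$ or all outside it. Put $\omega(e)=1$ in the first case and $\omega(e)=0$ in the second.

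Consider a face $F$ with boundary $\partial F$, and a face $F'$ incident to $H_F$. The vertices of $F$ are not in $H_F$, so $F'\ne F$. Since $\sum_{e\in\partial F}C_e=\partial F$, the sum $\sum_{e\in\partial F}\omega(e)$ is odd exactly when $F'\in\mathrm{int}(\partial F)$. For $F\ne o$ we have $\mathrm{int}(\partial F)=\{F\}$, so the sum is even. For $F=o$, the set $\mathrm{int}(\partial F)$ consists of all other faces, so the sum is odd. The total over all faces is therefore odd. But it counts each edge twice, a contradiction.
\end{proof}

We combine this claim with a layering in the spirit of~\cite{Thorup}, applied to a family of paths rather than to vertices.

\begin{claim}\label{claim:hubs}
Let $\mathcal R$ be a family of paths in $G$. In polynomial time we can give each vertex a list of at most $12(1+\log n)$ members of $\mathcal R$, such that every $R\in\mathcal R$ meets a member that is in the lists of all vertices of $R$.
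\end{claim}

\begin{proof}
Make two members adjacent if they meet. Distinct components of this graph use disjoint vertices of $G$, so assume there is only one. Run a breadth-first search from a member $R_0$, let \emph{layer} $i$ consist of the members at distance $i$, and let $r$ be a vertex of $R_0$. Members that meet are in equal or consecutive layers. In particular, each vertex lies on members of at most two layers.

Fix $i$, and let $U$ be the undirected union of the members of layers $0,\dots,i$. For a vertex $v$ of $U$, choose one of these members that contains $v$. This member and its ancestors in the search form the \emph{chain} of $v$. The union of the chain contains a path $P_v$ between $v$ and $r$. A chain has at most one member in each layer.

We build a decomposition tree whose nodes, called \emph{pieces}, are vertex sets. The root piece contains all vertices of members of layer $i$. Given a piece $K$, apply Claim~\ref{claim:three} and let $Z=P_u\cup P_v\cup P_w$. The children of $K$ are the nonempty intersections of $K$ with the components of $U\setminus Z$. The chains of $u,v,w$ have at most six members in layers $i-1$ and $i$, and we add these to the list of every vertex of $K$. Children are disjoint and have at most half the size of their parent. So a vertex is in at most $1+\log n$ pieces of this tree, which proves the bound on the lists.

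Let $R$ be in layer $i$, and let $K$ be the deepest piece that contains all its vertices. If $R$ avoided the set $Z$ of $K$, it would lie in a child of $K$. Hence $R$ meets a member of one of the three chains. That member is in layer $i-1$ or $i$, so it was added to the list of every vertex of $K$.
\end{proof}

\paragraph{Demands and strands.}
Fix a threshold $\alpha>0$. A \emph{demand} is an ordered pair $d=(s,t)$ of distinct vertices with $\lambda(s,t)\ge\alpha$. For each demand fix a feasible $s$-to-$t$ flow of value exactly $\alpha$ with acyclic support, and let $g$ be this flow divided by $\alpha$. Then $0\le g(e)\le\min\{1,c(e)/\alpha\}$ for every edge $e$.

We split $g$ into paths using the standard face potentials~\cite{Hassin,KNK}. Let $\ell(e)$ and $\rho(e)$ be the faces to the left and to the right of $e$. A real function on the edges is a circulation if and only if it has the form $\psi(\ell(e))-\psi(\rho(e))$ for a function $\psi$ on the faces. Let $\pi$ be the indicator of a directed $s$-to-$t$ path. Since $g-\pi$ is a circulation, there is a function $\psi$ with
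\begin{equation}\label{eq:potential}
\psi(\ell(e))-\psi(\rho(e))=g(e)-\pi(e)\qquad\text{for every edge } e .
\end{equation}

Let $\T=\mathbb R/\mathbb Z$ be the circle of length $1$. An \emph{arc} is a nonempty closed connected subset of $\T$, possibly a single point or all of $\T$. Its length is denoted by $|\cdot|$. A point of $\T$ is \emph{generic} for $d$ if it differs, modulo $1$, from the potential $\psi$ of every face. Define
\[
J_d(e)=\big[\psi(\rho(e)),\ \psi(\rho(e))+g(e)\big] \bmod 1 .
\]
By~\eqref{eq:potential}, the ends of this arc are the potentials of the two faces at $e$. For a vertex $v$, let $J_d(v)$ be the union of $J_d(e)$ over the edges incident to $v$. For a vertex set or a path $Z$, let $J_d(Z)=\bigcup_{v\in Z}J_d(v)$. For generic $\theta$, the \emph{strand} $Q_d(\theta)$ is the set of edges $e$ with $\theta\in J_d(e)$. A \emph{random strand} of $d$ is $Q_d(\theta)$ for a uniformly random $\theta$.

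\begin{claim}\label{claim:strands}
For every demand $d=(s,t)$:
\begin{enumerate}
\item Every strand is a simple directed $s$-to-$t$ path. A random strand uses an edge $e$ with probability $g(e)\le c(e)/\alpha$.
\item If $Z$ is nonempty and connected, then $J_d(Z)$ is an arc. For generic $\theta$, the strand $Q_d(\theta)$ meets $Z$ if and only if $\theta\in J_d(Z)$.
\end{enumerate}
\end{claim}

\begin{proof}
Since $g(e)\le1$, for generic $\theta$ the indicator of $\theta\in J_d(e)$ is
\[
\lfloor\psi(\rho(e))+g(e)-\theta\rfloor-\lfloor\psi(\rho(e))-\theta\rfloor
=\pi(e)+\lfloor\psi(\ell(e))-\theta\rfloor-\lfloor\psi(\rho(e))-\theta\rfloor .
\]
The right side is $\pi$ plus a circulation. So $Q_d(\theta)$ is an integral $s$-to-$t$ flow of value $1$. It lies in the acyclic support of $g$, hence it is a simple path. It uses $e$ with probability $|J_d(e)|=g(e)$.

Consecutive edges around a vertex $v$ share a face, so their arcs share a point. Thus $J_d(v)$ is an arc. The arcs of two adjacent vertices both contain the arc of the edge between them, so $J_d(Z)$ is an arc too. Finally, $v$ is on $Q_d(\theta)$ exactly when some edge at $v$ is, that is, when $\theta\in J_d(v)$.
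\end{proof}

In particular $J_d(s)=J_d(t)=\T$, and a random strand meets a connected set $Z$ with probability $|J_d(Z)|$. The strand changes only at non-generic points, so a demand has $O(n)$ distinct strands.

\paragraph{First and last vertices.}
We adapt the two positions used in~\cite{Thorup,CMW}. Let $P$ be a simple directed path and $v$ a vertex. Let $\first(v,P)$ be the earliest vertex $p$ of $P$ such that $v$ can send $\alpha/20$ units of flow in $G$ to the set of vertices of $P$ up to and including $p$. Let $\last(v,P)$ be the latest vertex $p$ such that the set of vertices of $P$ from $p$ on can send $\alpha/20$ units to $v$. If $v$ belongs to the set in question, the condition counts as satisfied. Either vertex may be undefined. We say that $P$ is a \emph{witness} for $(s,t)$ if $\first(s,P)$ and $\last(t,P)$ are both defined and the former is no later than the latter.

\section{The Labeling}\label{sec:labeling}

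For a fixed threshold $\alpha$, we design labels for a test that accepts $(s,t)$ when $\lambda(s,t)\ge\alpha$ and rejects it when $\lambda(s,t)<\alpha/20$. We treat edge capacities first. The test rests on the following lemma, which we prove in Section~\ref{sec:meet}.

\begin{lemma}\label{lem:meet}
In polynomial time we can partition the demands into at most $1+\log n$ classes, and choose for each demand $d$ one of its strands $R_d$, called its \emph{representative}, with the following property. If $d$ and $d'$ are in the same class and $R_d$ meets $R_{d'}$, then with probability at least $1/10$ a random strand $P$ of $d'$ satisfies $|J_d(P)|\ge1/10$.
\end{lemma}

Apply Claim~\ref{claim:hubs} to the representatives of each class separately. Call a demand $d'$ a \emph{hub} of a vertex $v$ if $R_{d'}$ is placed in a list of $v$. Each vertex has $O(\log^2n)$ hubs. Let $m=\lceil800\ln(2n^4)\rceil$. For every demand draw $m$ independent random strands, which we call its \emph{samples}.

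\stored{Every vertex $v$ stores the identities of its hubs in sorted order. For each sample $P$ of each of its hubs, $v$ stores the positions on $P$ of $\first(v,P)$ and $\last(v,P)$, or a mark that they are undefined.}

This takes $O(\log^4n)$ bits. The test accepts $(s,t)$ if, for some common hub of $s$ and $t$, at least $3m/40$ of the samples are witnesses for $(s,t)$. It runs in $O(\log^3n)$ time by merging the two lists of hubs.

\subsection{When $\lambda(s,t)<\alpha/20$}\label{sec:no}

Let $C$ be the edge set of a minimum $s$-to-$t$ cut, so $c(C)<\alpha/20$. We claim that every witness $P$ for $(s,t)$ uses an edge of $C$.

Suppose that $P$ does not. Decompose into paths the flow of value $\alpha/20$ that defines $\first(s,P)$. The paths that use $C$ carry at most $c(C)$ units in total, so some path avoids $C$. Hence $s$ reaches, in $G\setminus C$, a vertex of $P$ no later than $\first(s,P)$. This also holds if $s$ is itself such a vertex. Symmetrically, a vertex of $P$ no earlier than $\last(t,P)$ reaches $t$ in $G\setminus C$. Joining the two along $P$ gives an $s$-to-$t$ walk in $G\setminus C$, a contradiction.

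By Claim~\ref{claim:strands}, a random strand of any demand uses an edge of $C$ with probability at most $c(C)/\alpha$. It is therefore a witness for $(s,t)$ with probability less than $1/20$.

\subsection{When $\lambda(s,t)\ge\alpha$}\label{sec:yes}

Now $d=(s,t)$ is a demand, and both $s$ and $t$ lie on $R_d$. By Claim~\ref{claim:hubs}, they have a common hub $d'$ in the class of $d$ such that $R_{d'}$ meets $R_d$. We claim that every simple directed path $P$ with $|J_d(P)|\ge1/10$ is a witness for $(s,t)$.

For each generic $\theta\in J_d(P)$, let $z(\theta)$ be the first vertex of $Q_d(\theta)$ that lies on $P$. Let $p$ be a median of $z(\theta)$ along $P$. That is, the values $\theta$ with $z(\theta)$ no later than $p$ have measure at least $1/20$, and so do those with $z(\theta)$ no earlier than $p$.

Take the strands of the first kind, stop each at $z(\theta)$, and give it weight $\alpha$ times its measure. By Claim~\ref{claim:strands} this is a feasible flow, and it sends at least $\alpha/20$ units from $s$ to the vertices of $P$ up to $p$. So $\first(s,P)$ is no later than $p$. The strands of the second kind, each started at $z(\theta)$, show in the same way that $\last(t,P)$ is no earlier than $p$. Thus $P$ is a witness.

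By Lemma~\ref{lem:meet}, a random strand of $d'$ is therefore a witness for $(s,t)$ with probability at least $1/10$.

The fraction $3/40$ used by the test is at distance $1/40$ from both $1/20$ and $1/10$. By Hoeffding's inequality, in either of the two cases the number of witnesses among the samples of a relevant demand is on the wrong side of $3m/40$ with probability at most $e^{-m/800}\le1/(2n^4)$. There are at most $n^4$ choices of $s$, $t$ and a demand. So with probability at least $1/2$ the test is correct on all pairs. We check this by computing all values $\lambda(s,t)$, and draw new samples if it fails. We have proved the following.

\begin{corollary}\label{cor:test}
For every $\alpha>0$ there are labels of $O(\log^4n)$ bits, computable in expected polynomial time, and an $O(\log^3n)$-time test that accepts every pair with $\lambda(s,t)\ge\alpha$ and rejects every pair with $\lambda(s,t)<\alpha/20$.
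\end{corollary}

To estimate the flow, let $\alpha_i=(21/20)^i$ for $i=0,1,\dots$, up to the first value that exceeds $nW$.

\stored{Every vertex stores its label from Corollary~\ref{cor:test} for each of these $O(\log(nW))$ thresholds.}

If all tests reject, then $\lambda(s,t)<1$, so $\lambda(s,t)=0$ and we return $0$. Otherwise let $\alpha_i$ be the largest accepting threshold, and return $\tilde\lambda=\alpha_i/20$, represented by $i$. Acceptance gives $\tilde\lambda\le\lambda(s,t)$. Either the next threshold rejects or $\alpha_i>nW\ge\lambda(s,t)$. In both cases $\lambda(s,t)<\frac{21}{20}\alpha_i=21\tilde\lambda$. Given Lemma~\ref{lem:meet}, this proves Theorem~\ref{thm:main} for edge capacities.

\subsection{When the vertices have capacities}\label{sec:vertex}

Suppose now that an $s$-to-$t$ flow may pass at most $c(v)$ units through each vertex $v\notin\{s,t\}$. A cut is then a set of edges and of vertices other than $s,t$ that intersects every $s$-to-$t$ path. Define demands, strands and hubs using such flows. Claim~\ref{claim:strands} and Lemma~\ref{lem:meet} hold for any choice of acyclic flows. In addition, a random strand of a demand contains a vertex $v$ other than its two ends with probability at most $c(v)/\alpha$. The only new issue is that a flow ignores the capacities of its own ends.

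Call a vertex \emph{small} if $c(v)<\alpha/40$. From each sample we remove those of its two ends that are small, and call the result a \emph{trimmed} strand. An empty path is never a witness. In the definitions of $\first(v,P)$ and $\last(v,P)$ we use $\alpha/40$ units, and require the flow to respect the capacity of every vertex other than $v$, including those on $P$.

\stored{In addition, every vertex $v$ stores its own identity. For each of its hubs $(s',t')$ and each $x\in\{s',t'\}\setminus\{v\}$, it stores whether $\lambda(v,x)\ge\alpha$ and whether $\lambda(x,v)\ge\alpha$.}

If $s$ or $t$ is an end of a common hub, these bits answer the test directly. Otherwise we accept if at least $3m/80$ samples of some common hub are witnesses.

\paragraph{Given $\lambda(s,t)<\alpha/40$.}
Let $C$ be a minimum cut. Its vertices are small, so none of them is an end that survives trimming. Hence a random trimmed strand of any demand intersects $C$ with probability at most $c(C)/\alpha<1/40$. The flows that define $\first(s,P)$ and $\last(t,P)$ respect all capacities in $C$, because $s,t\notin C$. As in Section~\ref{sec:no}, every witness intersects $C$. So the probability of a witness is less than $1/40$.

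\paragraph{Given $\lambda(s,t)\ge\alpha$.}
Let $d=(s,t)$ and $d'=(s',t')$ be as in Section~\ref{sec:yes}. We may assume that $\{s,t\}$ and $\{s',t'\}$ are disjoint. A random strand of $d'$ contains a small vertex of $\{s,t\}$ with probability at most $2/40$. So with probability at least $1/10-2/40=1/20$, a random strand $P$ of $d'$ contains no such vertex and satisfies $|J_d(P)|\ge1/10$.

Fix such a strand and let $P^\circ$ be its trimmed version. The strands of $d$ that contain a small vertex of $\{s',t'\}$ have measure at most $2/40$. Hence $|J_d(P^\circ)|\ge1/20$. The median argument gives a vertex $p$ of $P^\circ$, a flow of exactly $\alpha/40$ units from $s$ to the vertices up to $p$, and such a flow from the vertices from $p$ on to $t$.

Both flows respect all capacities, except possibly those of $s$ and $t$. The first flow touches $t$ only if $t\in P^\circ$. In that case $t$ is not small, so its capacity is respected too. The same holds for the second flow and $s$. Thus $P^\circ$ is a witness, and the probability of a witness is at least $1/20$.

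With $m=\lceil3200\ln(2n^4)\rceil$, Corollary~\ref{cor:test} follows with $\alpha/40$ in place of $\alpha/20$. Returning $\alpha_i/40$ gives the ratio $42$.

\section{When Two Representatives Meet}\label{sec:meet}

It remains to prove Lemma~\ref{lem:meet}. Arbitrary representatives would not do, since two flows can be disjoint except for one thin strand of each. We choose a strand that is closely flanked on both sides by a constant fraction of its flow.

\subsection{An auxiliary construction}

Let $d$ be a demand and $A$ an arc of length $2/5$. The \emph{lens} of $A$ is
\[
\In_d(A)=\{v: J_d(v)\subseteq A\}.
\]
Informally, it consists of the vertices lying strictly between the two strands at the ends of $A$. Disjoint arcs have disjoint lenses, and neither end of $d$ is in a lens of $d$.

The \emph{width} $w(d)$ is the minimum of $|\In_d(A)|$ over all arcs $A$ of length $2/5$. Let $A_d$ attain this minimum, and let $\theta_d$ be its midpoint. Since arcs are closed, a small enough rotation of $A_d$ adds no vertex to its lens. We may therefore take $\theta_d$ to be generic. The lens changes only when an end of the arc passes the potential of a face, so $A_d$ can be found in polynomial time.

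We define the representative of $d$ to be $R_d=Q_d(\theta_d)$, and the class of $d$ to be $\lfloor\log(1+w(d))\rfloor$. There are at most $1+\log n$ classes. Let $\Out_d$ be the set of vertices outside $\In_d(A_d)$.

\begin{claim}\label{claim:out}
The set $\Out_d$ is connected.
\end{claim}

\begin{proof}
Let $d=(s,t)$ and $v\in\Out_d$, and pick $\theta\in J_d(v)\setminus A_d$. We connect $v$ to $s$ inside $\Out_d$.

Suppose first that an edge at $v$ carries flow. Then $J_d(v)$ has positive length. As $A_d$ is closed, we may choose $\theta$ to be generic. The strand $Q_d(\theta)$ contains $v$ and $s$. Each of its vertices has $\theta$ in its arc, so it lies in $\Out_d$.

Otherwise $J_d(v)=\{\theta\}$. Follow an undirected path from $v$ towards $s$, and stop at the first vertex $u$ incident to an edge that carries flow. The arc of each vertex before $u$ is a single point, and consecutive arcs intersect. So all these arcs equal $\{\theta\}$, and $\theta\in J_d(u)$. The path from $v$ to $u$ is thus in $\Out_d$, and the first case applies to $u$.
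\end{proof}

The next claim is the halving step. It says that a flow cannot hide in the narrowest lens of another flow of the same class.

\begin{claim}\label{claim:halving}
If $d$ and $d'$ are in the same class, then a random strand of $d'$ meets $\Out_d$ with probability at least $1/5$.
\end{claim}

\begin{proof}
By Claims~\ref{claim:strands} and~\ref{claim:out}, the set $B=J_{d'}(\Out_d)$ is an arc, and the probability in question is $|B|$. Suppose that $|B|<1/5$. Then $\T\setminus B$ contains two disjoint arcs $A',A''$ of length $2/5$. Every vertex $v\in\Out_d$ has $J_{d'}(v)\subseteq B$. So the disjoint lenses $\In_{d'}(A')$ and $\In_{d'}(A'')$ are both contained in $\In_d(A_d)$.

The source $s'$ of $d'$ has $J_{d'}(s')=\T$. It is therefore in neither of these two lenses. It is not in $\Out_d$ either, so it belongs to $\In_d(A_d)$. Hence $w(d)\ge2w(d')+1$, that is, $1+w(d)\ge2(1+w(d'))$. This contradicts the assumption that $d$ and $d'$ are in the same class.
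\end{proof}

\subsection{The intersection}

Divide $A_d$ into four consecutive arcs of length $1/10$. The first and last are the \emph{outer quarters} of $d$, and the middle two are its \emph{inner quarters}. The union of the inner quarters is the \emph{core} of $d$, and their common point is $\theta_d$. Removing two points disconnects the circle, which gives two facts about any arc $B$:
\begin{enumerate}
\item[(a)] If $B$ contains a point of the core and a point outside $A_d$, then it contains an outer quarter.
\item[(b)] If $B$ contains $\theta_d$ and a point outside the core, then it contains an inner quarter.
\end{enumerate}

Let $d=(s,t)$ and $d'=(s',t')$ be in the same class, and suppose that $R_d$ meets $R_{d'}$. We must find strands $P$ of $d'$, of total measure at least $1/10$, with $|J_d(P)|\ge1/10$. We distinguish three cases, according to where the source of each demand lies relative to the core of the other.

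\paragraph{The arc $J_d(s')$ intersects the core of $d$.}
By Claim~\ref{claim:halving}, the strands of $d'$ that meet $\Out_d$ have measure at least $1/5$. Let $P$ be one of them. The arc $J_d(P)$ contains a point outside $A_d$. Since $s'\in P$, it also contains a point of the core of $d$. By~(a), $|J_d(P)|\ge1/10$.

\paragraph{The arc $J_{d'}(s)$ intersects the core of $d'$.}
Apply the previous argument with the roles of $d$ and $d'$ exchanged. It gives strands $Q$ of $d$, of measure at least $1/5$, for each of which $J_{d'}(Q)$ contains an outer quarter of $d'$. There are two outer quarters. So one of them, say $B$, is contained in $J_{d'}(Q)$ for a set of strands $Q$ of measure at least $1/10$. For every generic $\theta'\in B$, the strand $P=Q_{d'}(\theta')$ meets all these strands, by Claim~\ref{claim:strands}. Hence $|J_d(P)|\ge1/10$, and such strands $P$ have measure at least $|B|=1/10$.

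\paragraph{Neither of the above holds.}
Consider the arc $J_{d'}(R_d)$. It contains $\theta_{d'}$, because $R_d$ meets $R_{d'}$. It also contains $J_{d'}(s)$, which lies outside the core of $d'$. By~(b), it contains an inner quarter $B$ of $d'$.

For generic $\theta'\in B$, the strand $P=Q_{d'}(\theta')$ meets $R_d$, so $J_d(P)$ contains $\theta_d$. It also contains $J_d(s')$, which lies outside the core of $d$. By~(b) again, $|J_d(P)|\ge1/10$. These strands $P$ have measure at least $|B|=1/10$.

\medskip
This completes the proof of Lemma~\ref{lem:meet}, and with it the proof of Theorem~\ref{thm:main}.

\section{When the Answer Must Be Exact}\label{sec:exact}

Finally, we show that exact flow labels have polynomial size. The argument is a counting argument on a grid, of the kind used for distance labels in~\cite{GPPR}.

\begin{claim}
Every exact flow labeling scheme for directed planar graphs needs labels of $\Omega(\sqrt n)$ bits, even for acyclic graphs with capacities $O(n)$.
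\end{claim}

\begin{proof}
Let $M$ be a $k\times k$ binary matrix. Take the vertices $(a,b)$ for $1\le a\le k$ and $1\le b\le k+1$. Add horizontal edges $(a,b)\to(a-1,b)$ of capacity $2k^2$, and vertical edges $(a,b)\to(a,b+1)$ of capacity
\[
C(a,b)=2(k-b)+1+M_{a,b}.
\]
These vertical capacities are at most $2k$ and decrease with $b$. For $1\le i,j\le k$ let $s_i=(i,1)$ and $t_j=(1,j+1)$.

For every $a\le i$, send $C(a,j)$ units from $s_i$ along row $1$ to column $a$, up to row $j+1$, and along that row to $t_j$. This flow is feasible, and it saturates all edges that leave the set $\{(a,b):a\le i,\ b\le j\}$. Hence $\lambda(s_i,t_j)=\sum_{a\le i}C(a,j)$. Taking differences, the labels of the $2k$ vertices $s_i,t_j$ determine all $k^2$ bits of $M$. So for some $M$, one of these labels has $\Omega(k)=\Omega(\sqrt n)$ bits.
\end{proof}

\end{document}
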